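\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}^{d-1}}
\def\wto{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Kac--Potts dynamics and mean curvature flow]{Compactness for nonlocal interface energies and the mean curvature limit of the Kac--Potts dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Glauber dynamics of the Potts model with a Gaussian interaction of range $R$, at zero or slowly vanishing temperature, converges on every length scale $R\ll L\ll R^2$ to multiphase mean curvature flow in the sense of Brakke. The result holds for all times, in every dimension and for any number of colours. It rests on a compactness criterion for energies of Bourgain--Brezis--Mironescu type which identifies the limits of the energy density and of its stress tensor.
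\end{abstract}

\maketitle

\section{Introduction}

We prove a compactness criterion for nonlocal interface energies and use it to derive the motion by mean curvature of a network of grain boundaries from a stochastic spin system. Let $d\geq2$, $\T=\R^d/\Z^d$ and $\Lambda_L=L^{-1}\Z^d/\Z^d$. A configuration $\chi$ gives each site of $\Lambda_L$ one of $q\ge2$ colours. The sites are updated at the rings of independent Poisson clocks, and the site $x$ then takes the colour $i$ with probability
\begin{equation}\label{potts}
p_x(i)=\frac{\exp(-\beta U_x(i))}{\sum_j\exp(-\beta U_x(j))},\qquad U_x(i)=\sum_{y\in\Lambda_L}J(x-y)\,\sigma(i,\chi_y).
\end{equation}
If $\beta=\infty$, then $p_x$ is uniform on the minimizers of $U_x$. The numbers $\sigma(i,j)=\sigma_{ij}$ are the surface tensions; the standard Potts model has $\sigma_{ij}=1$ for $i\ne j$ and $\sigma_{ii}=0$. The interaction has a range of $R$ lattice spacings:
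\[
J(x)=R^{-d}\sum_{k\in\Z^d}G\Big(\frac{x+k}{\eps}\Big)\quad(x\neq0),\qquad J(0)=0,\qquad \eps=\frac RL,
\]
where $G$ is the standard Gaussian density on $\R^d$.

We first recall what is known about compactness. Bourgain, Brezis and Mironescu \cite{BBM} showed that a uniform bound on nonlocal Dirichlet forms with concentrating kernels can replace a bound on the gradient; see also \cite{Ponce}. Ignat, Ignat and Stancu-Dumitru \cite{IIS} put such forms in the place of the compact embedding in the Aubin--Lions--Simon lemma. They split a function into its average at the scale of the kernel and a remainder, and control both pieces by the form. This lets them take the diffusive limit of a nonlocal equation that has no smoothing effect, using energy estimates instead of barriers.

That approach suits \eqref{potts}, which has no smoothing effect and, for $q\geq3$, no comparison principle, and whose Hamiltonian is a form of the same kind. However, strong convergence of the configurations does not identify the limit. The law of motion is expressed through the energy density, so we need a criterion that also describes the limit of this density.

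Let $\cP\subset\R^q$ be the simplex of probability vectors. We identify the colours with its vertices and put $\sigma(u,u')=\sum\sigma_{ij}u_iu'_j$ for $u,u'\in\R^q$. We always assume that

\smallskip
(H1) $\sigma$ is a distance on $\{1,\dots,q\}$.
\smallskip

\noindent Let $P$ be the convolution with $G_\eps=\eps^{-d}G(\cdot/\eps)$ and let $\kappa=\sqrt{\pi/2}$. The energy density $e$ and the stress tensor $T$ of a map $p:\T\to\cP$ are defined by
\begin{gather*}
e^z(x)=\frac\kappa\eps\,\sigma\big(p(x),p(x+\eps z)\big),\qquad e=\int G(z)e^z\,dz=\frac\kappa\eps\,\sigma(p,Pp),\\
T(x)=2e(x)I-\int_0^1\!\!\int G(z)\,z\otimes z\;e^z(x-\tau\eps z)\,dz\,d\tau .
\end{gather*}
The integral $\int T:\nabla\xi$ is the derivative of $\int e$ when $p$ is transported by the vector field $\xi$.

A \emph{partition} is a map $\chi\in BV(\T)$ with values in the set of colours. Its surface energy is the measure $\mu_\chi=\sum_{i<j}\sigma_{ij}\cH\llcorner\Sigma_{ij}$, where $\Sigma_{ij}$ is the interface between the colours $i$ and $j$. Let $\cC_{ij}$ be the discrete set of the lengths $\sigma_{ik_1}+\sigma_{k_1k_2}+\dots+\sigma_{k_mj}$ of all finite chains of colours from $i$ to $j$. We call $\mu$ an \emph{interface measure for $\chi$} if $\mu=\theta\,\cH\llcorner\Sigma$, where $\Sigma$ is countably rectifiable and contains the interfaces of $\chi$, and
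\[
0<\theta(x)\in\cC_{ij}\quad\text{for $\cH$-a.e. }x\in\Sigma,
\]
$i$ and $j$ being the traces of $\chi$ on the two sides of $\Sigma$ at $x$. Then $\mu\geq\mu_\chi$, and for the standard Potts model $\theta$ is an integer. We write $\nu$ for a unit normal to $\Sigma$.

Our compactness criterion reads as follows.

\begin{theorem}\label{tool}
Assume (H1). Let $\eps_n\to0$, let $p_n:\T\to\cP$ be measurable, and let $e_n$, $T_n$ be defined with $\eps=\eps_n$. Suppose that
\begin{gather}
\int_\T e_n\leq M,\label{hyp1}\\
\Big|\int_\T T_n:\nabla\xi\Big|\leq M\big(\|\xi\|_\infty+|\log\eps_n|^{-5}\|\nabla\xi\|_\infty\big)\quad\text{for all }\xi\in C^1(\T;\R^d),\label{hyp2}\\
\sum_{i=1}^q\int_{\{G_{\eps_n}*p_{n,i}>7/8\}}(1-p_{n,i})\leq M\eps_n^2.\label{hyp3}
\end{gather}
Then there are a partition $\chi$ and an interface measure $\mu$ for $\chi$ such that, along a subsequence,
\[
p_n\to\chi\ \text{ in }L^1(\T),\qquad e_n\wto\mu,\qquad T_n\wto(I-\nu\otimes\nu)\mu .
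\]
\end{theorem}

Condition \eqref{hyp3} excludes a thin dust of one colour inside another. The constant maps $p_n=(1-\eps_n,\eps_n,0,\dots,0)$ show that it cannot be dropped.

We now specify the assumptions on the dynamics. The parameters $R$ and $\beta$ depend on $L$, and $L\to\infty$. The clocks ring at rate $2/\eps^2$. We denote by $\chi^L(t)$ the configuration at time $t$, extended as a constant to the cube of side $1/L$ centred at each site. Its energy measure is
\[
\mu^L_t=\frac{\kappa}{\eps L^d}\sum_{x\in\Lambda_L}\chi_x\cdot U_x\;\delta_x .
\]
We assume the following.

\smallskip
(H2) $|\zeta|_\sigma^2:=-\sigma(\zeta,\zeta)>0$ for every $\zeta\in\R^q\setminus\{0\}$ with $\sum\zeta_i=0$.

\smallskip
(H3) $L/R\to\infty$, $L/R^2\to0$ and $\log^6(L/R)\leq\beta\leq\infty$.

\smallskip
(H4) The initial configurations are deterministic, $\chi^L(0)\to\chi^0$ in $L^1(\T)$, and $\mu^L_0\wto\mu^0$.
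\smallskip

\noindent Hypotheses (H1) and (H2) come from \cite{EO}, and the standard Potts model satisfies them. Every sequence of configurations of bounded energy satisfies (H4) along a subsequence. The restrictions to $\Lambda_L$ of a piecewise smooth partition $\chi^0$ satisfy it with $\mu^0=\mu_{\chi^0}$.

The limit is described by Brakke's notion of solution \cite{Brakke}, strengthened by a law of motion for the phases as in \cite{KT,ST}. Let $\chi\in C([0,\infty);L^1(\T))$ take values in the partitions, and let $(\mu_t)_{t\geq0}$ be finite nonnegative measures. We call $(\chi,\mu)$ a \emph{multiphase Brakke flow} if the following four properties hold.

\smallskip
(B1) For a.e. $t$, $\mu_t$ is an interface measure for $\chi(t)$.

\smallskip
(B2) There is a field $H\in L^2(\mu_t\,dt)$, parallel to $\nu$, such that for a.e. $t$ and all $\xi\in C^1(\T;\R^d)$
\[
\int(I-\nu\otimes\nu):\nabla\xi\,d\mu_t=-\int H\cdot\xi\,d\mu_t .
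\]

(B3) For all $0\leq t_1<t_2$ and all nonnegative $\phi\in C^1([t_1,t_2]\times\T)$,
\[
\int\phi(t_2)\,d\mu_{t_2}-\int\phi(t_1)\,d\mu_{t_1}\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+H\cdot\nabla\phi-\phi|H|^2\big)\,d\mu_t\,dt .
\]

(B4) $\chi\in BV_{loc}((0,\infty)\times\T)$ and $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ for every $i$.
\smallskip

\noindent Property (B2) contains the balance of forces at junctions, and (B4) says that each interface moves with velocity $H$. Let $\mathcal B$ be the set of these flows with $\chi(0)=\chi^0$ and $\mu_0=\mu^0$, and let $\|\cdot\|_*$ be the norm dual to that of $C^1(\T)$. The next theorem is our main result.

\begin{theorem}\label{main}
Let $d\geq2$ and $q\geq2$, and assume (H1)--(H4). Then $\mathcal B$ is not empty, and for every $t_*>0$
\begin{equation}\label{limit}
\inf_{(\chi,\mu)\in\mathcal B}\Big\{\sup_{0\le t\leq t_*}\|\chi^L(t)-\chi(t)\|_{L^1}+\int_0^{t_*}\|\mu_t^L-\mu_t\|_*\,dt\Big\}\longrightarrow0\quad\text{in probability.}
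\end{equation}
\end{theorem}

The statement involves a set of flows because the continuation of a network after a change of topology need not be unique \cite{FHLS}. Before such a change we obtain a law of large numbers. Let $\cG_t(x)=(4\pi t)^{-(d-1)/2}\exp(-|x|^2/4t)$, and regard measures on $\T$ as periodic measures on $\R^d$.

\begin{corollary}\label{cor}
Assume (H1)--(H4).

1. If $\cG_t*\mu^0<2\min_{i\neq j}\sigma_{ij}$ everywhere for $0<t<t_0$, then every $(\chi,\mu)\in\mathcal B$ satisfies $\mu_t=\mu_{\chi(t)}$ for a.e. $t<t_0$.

2. Consider the standard Potts model with $d=2$. Let $\bar\chi(t)$, $0\le t\leq t_*$, be a strong solution in the sense of \cite{FHLS}, that is, a network of smooth curves that move by curvature and meet in threes at $120^\circ$. Suppose that the curves stay in a compact subset of $(0,1)^2$, that $\chi^0=\bar\chi(0)$ and that $\mu^0=\mu_{\chi^0}$. Then \eqref{limit} holds with the single pair $(\bar\chi,\mu_{\bar\chi})$ in place of $\mathcal B$.
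\end{corollary}

The Potts dynamics at or near zero temperature has served as a model of curvature-driven grain growth since \cite{ASGS}. Enlarging the range of the interaction is a usual way to reduce lattice effects \cite{HGSG}. The problem of deriving interface motion from spin dynamics is discussed in \cite{Spohn}.

The rigorous derivations known to us concern two phases. For the Ising model with a Kac potential at a fixed subcritical temperature, De Masi, Orlandi, Presutti and Triolo \cite{DOPT} obtained mean curvature flow up to the first singularity, with $L/R$ logarithmic in $R$. Katsoulakis and Souganidis \cite{KS} went past singularities, with $L/R$ at most a small power of $R$. Lacoin, Simenhaus and Toninelli \cite{LST} obtained an anisotropic flow for the planar nearest neighbour Ising model at zero temperature. These proofs use comparison principles. We know of no earlier derivation of a flow with junctions from a spin system.

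Among deterministic approximations, the closest to \eqref{potts} is threshold dynamics, which decreases the energy $\int e$, as Esedo\u{g}lu and Otto \cite{EO} discovered. Laux and Otto \cite{LO1,LO2} proved its convergence for several phases under the assumption that no energy is lost in the limit. We borrow from these papers the subadditivity of the energy and the commutator calculus for its localization. Unconditional results for Allen--Cahn systems were recently obtained in \cite{LT} for a specially constructed potential, and in \cite{DFWW} in the plane.

We make no assumption on the convergence of the energies at positive times. The triangle inequality implies that $T$ is almost positive semidefinite, and almost a multiple of a projection wherever it is almost degenerate. A positive tensor with bounded divergence must degenerate where it concentrates, a principle found in \cite{DPR,Serre}. Together these facts determine the limit of $T$ in every dimension.

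The energy estimates are carried out on the lattice, without passing through a mean field equation, and this is why we reach all $L\ll R^2$. At $L\sim R^2$ an interface advances by about one site per update of each spin, and we expect the lattice to affect the limit, as it does for discrete threshold dynamics \cite{MY}. Our proof uses the Gaussian form of $J$ and needs $\beta\to\infty$. It does not cover a fixed positive temperature or a fixed range.

Section \ref{sec2} contains the proof of Theorem \ref{tool}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec3}.

\section{Compactness tools}\label{sec2}

We use the basic theory of $BV$ functions \cite{AFP} and the two following results.

\begin{theorem}[{\cite[5.5(1)]{Allard}}]\label{allard}
Let a $(d-1)$-varifold with weight $\mu$ have locally bounded first variation. If $\limsup_{r\to0}r^{1-d}\mu(B_r(x))>0$ for $\mu$-a.e. $x$, then the varifold is rectifiable.
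\end{theorem}

\begin{theorem}[{\cite{Brenier}, \cite[Th.~4.4]{McCann}}]\label{brenier}
Let $f_0,f_1$ be compactly supported probability densities on $\R^d$. There is a convex function $\psi$ such that $\nabla\psi$ pushes $f_0$ forward to $f_1$. The map $\nabla\psi$ is unique $f_0$-a.e., and $f_1(\nabla\psi)\det\nabla^2\psi=f_0$ holds $f_0$-a.e., with the Hessian in the sense of Alexandrov.
\end{theorem}

The number $\sigma(u,u')$ is the mean distance between independent colours with laws $u$ and $u'$. Hence, for $u,u',u''\in\cP$,
\begin{equation}\label{tri}
\sigma(u,u'')\leq\sigma(u,u')+\sigma(u',u''),\qquad |u-u'|+1-\max_iu_i\leq C\sigma(u,u').
\end{equation}

Functions on $\T$ are regarded as periodic functions on $\R^d$. Let $\omega(x)=c_d\exp(-|x|)$ have integral one. Given $N\geq1$, we put $\ell=N\eps$ and $\omega_\ell=\ell^{-d}\omega(\cdot/\ell)$, and we write $\bar f=\omega_\ell*f$. We denote by $g$ and $G_\perp$ the standard Gaussian densities on $\R$ and on a hyperplane $\nu^\perp$.

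The proof of Theorem \ref{tool} relies on three lemmas, which we prove at the end of the section.

\begin{lemma}\label{rigid}
There are constants $C_0,C$, depending only on $d$, such that the following holds at every point, for every measurable $p:\R^d\to\cP$, every $N\geq1$ and every unit vector $\nu$. First,
\begin{equation}\label{growth}
\overline{e^z}\leq C\exp(2|z|)\,\bar e\qquad\text{for all }z\in\R^d.
\end{equation}
Second, $\lambda_\nu:=\bar T\nu\cdot\nu+C_0\bar e/N$ is nonnegative, and
\begin{equation}\label{rigid1}
|\bar T-\bar e\,(I-\nu\otimes\nu)|+\int_{\nu^\perp}G_\perp(y)(1+|y|^2)\,\overline{e^y}\,dy\leq C\,\bar e^{\,4/5}\lambda_\nu^{1/5}.
\end{equation}
\end{lemma}

\begin{lemma}\label{field}
Let $A\subset\R^d$ be compact, with $|A|>0$. There is a Lipschitz field $\xi:\R^d\to\R^d$ with symmetric gradient such that
\[
|\xi|\leq C(d)|A|^{1/d},\qquad 0\leq\nabla\xi\leq I\ \text{ a.e.},\qquad\dv\xi\geq\tfrac12\ \text{ a.e. in }A.
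\]
\end{lemma}

\begin{lemma}\label{line}
Let $u:\R\to\cP$ be measurable, equal to the colour $i$ near $-\infty$ and to the colour $j$ near $+\infty$. Put $\Phi(s)=\int_\R\sigma(u(t),u(t+s))\,dt$. Then, with a universal constant $C$,
\[
\dist\Big(\kappa\int_\R g\,\Phi\,ds,\ \cC_{ij}\Big)\leq C\int_\R(2-s^2)g\,\Phi\,ds .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{tool}]
We often omit the index $n$, and we put $\eta=|\log\eps|^{-5}$. Constants depend on $d$, $\sigma$ and $M$. By \eqref{growth}, $\int_\T e^z\leq C\exp(2|z|)$ and $\int_\T|T|\leq C$.

By \eqref{hyp2} and the Hahn--Banach theorem, there are measures $b$ and $Y$ such that
\begin{equation}\label{div}
\int T:\nabla\xi=\int b\cdot\xi+\int Y:\nabla\xi,\qquad\int_\T|b|\leq C,\qquad\int_\T|Y|\leq C\eta .
\end{equation}
We may take $b$ and $Y$ to be bounded functions: mollify the identity at a very small scale, and add to $Y$ the difference between $T$ and its mollification. Then \eqref{div} holds on $\R^d$ for all compactly supported Lipschitz fields, and it also holds for $\bar T,\bar b,\bar Y$.

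\medskip
\textbf{Step I. Compactness in $L^1(\T)$.}
As in \cite{IIS}, we write $p=Pp+(p-Pp)$. By \eqref{tri},
\begin{equation}\label{split}
|p-Pp|+1-\max_ip_i\leq C\eps e,\qquad|\nabla Pp|\leq C\int G(z)|z|\,e^z\,dz .
\end{equation}
Thus $\omega_\eps*|\nabla Pp|\leq C\,\omega_\eps*e$ by \eqref{growth}. Along a subsequence, $e_n\wto\mu$ and $p_n\to\chi$ in $L^1$, where $\chi$ is a partition and
\begin{equation}\label{ac}
|\nabla\chi|\leq C\mu .
\end{equation}

\medskip
\textbf{Step II. Concentration of the energy.}
Let $Z=\{\max_i(Pp)_i\leq7/8\}$, and for $K\geq1$ let $Z_K=\{\dist(\cdot,Z)\leq K\eps\}$. Since $|\nabla Pp|\leq C/\eps$, \eqref{tri} gives $c\in(0,1)$ such that $e\geq c/\eps$ on $B_{c\eps}(x)$ for every $x\in Z$. Hence
\begin{equation}\label{seed}
\int_{B_\eps(x)}e\geq c'\eps^{d-1}\qquad(x\in Z).
\end{equation}
A maximal $2\eps$-separated subset of $Z\subset\T$ therefore has at most $C\eps^{1-d}$ points.

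For $x\notin Z$, let $i(x)$ be the colour with $(Pp)_{i(x)}>7/8$; it is locally constant. Put $u(x)=1-p_{i(x)}(x)$ outside $Z$ and $u=0$ on $Z$. Then $\int u\leq M\eps^2$ by \eqref{hyp3}. If $x\notin Z_K$ and $|z|\leq K$, then $i(x+\eps z)=i(x)$, so $e^z(x)\leq C\eps^{-1}(u(x)+u(x+\eps z))$. For $|z|>K$ we use the decay of $G$. We obtain
\begin{equation}\label{conc}
|Z_K|\leq CK^d\eps,\qquad\int_{\T\setminus Z_K}e\leq C\Big(\eps+\frac1K\Big).
\end{equation}

\medskip
\textbf{Step III. The form of the stress tensor.}
Let $1\leq N\leq\eps^{-1/(3d)}$. By Lemma \ref{rigid}, the matrix $\widetilde T=\bar T+C_0N^{-1}\bar eI$ is positive semidefinite. Let $\lambda(x)\le C\bar e(x)$ be its least eigenvalue. Choose a corresponding eigenvector measurably, and let $\Pi(x)$ be the projection onto its orthogonal complement. By \eqref{conc},
\[
\int_{\T\setminus Z_{2N^2}}\lambda\leq C\int_{\T\setminus Z_{N^2}}e+C\int_{|y|>N}\omega\leq\frac CN .
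\]
If $Z\ne\emptyset$, apply Lemma \ref{field} to $A=Z_{2N^2}\cap[0,1]^d$. The resulting field satisfies $|\xi|\leq CN^2\eps^{1/d}\leq C/N$. Fix $0\leq\psi\in C_c^1(\R^d)$ with $\psi=1$ on $[0,1]^d$. By \eqref{div},
\[
\frac12\int_A\lambda\leq\int\psi\,\widetilde T:\nabla\xi\leq\int\bar T:\nabla(\psi\xi)+\frac CN\leq C\Big(\frac1N+\eta\Big).
\]
Now \eqref{rigid1} and H\"older's inequality give
\begin{equation}\label{equi}
\int_\T|\bar T-\bar e\,\Pi|\leq C\big(N^{-1/5}+|\log\eps|^{-1}\big).
\end{equation}

Take $N=\eps^{-1/(3d)}$, so that $\ell\to0$. A subsequence of the varifolds $\bar e\,dx\otimes\delta_{\Pi(x)}$ converges to a varifold $\mathcal V$ with weight $\mu$. By \eqref{equi}, $\int B:T_n\to\int B(x):\Pi\,d\mathcal V(x,\Pi)$ for every continuous matrix field $B$. By \eqref{hyp2}, $\mathcal V$ has bounded first variation.

\medskip
\textbf{Step IV. Rectifiability.}
Let $\varphi\in C_c^\infty(B_2)$ be radial and nonincreasing, with $\varphi=1$ on $B_1$. For $\eps\leq r\leq1$ put
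\[
\Theta(x,r)=r^{1-d}\int\varphi\Big(\frac{y-x}r\Big)e(y)\,dy .
\]
Fix $x$ and $r$, and write $z=(y-x)/r$. Let $w(y)=(d-1)\varphi(z)+z\cdot\nabla\varphi(z)$ and $\xi(y)=\varphi(z)(y-x)$. Then $-r^d\partial_r\Theta=\int we$. Since $z\otimes\nabla\varphi(z)$ is negative semidefinite, $w\leq\Pi:\nabla\xi$ for every projection $\Pi$ onto a hyperplane.

We use Step III with $N=(r/\eps)^{1/(3d)}$. Then $\ell/r\leq1/N$, and $|w-\bar w|\leq CN^{-1}\exp(-|z|/2)$. Moreover $\int\bar we=\int w\bar e\leq\int\bar e\,\Pi:\nabla\xi$. By \eqref{div},
\[
-r^d\partial_r\Theta(x,r)\leq C\int_{\R^d}\exp\Big(-\frac{|y-x|}{2r}\Big)k_r(y)\,dy,\qquad k_r=\frac eN+|\bar T-\bar e\,\Pi|+r|\bar b|+|\bar Y| .
\]
Divide $\R^d$ into cubes of diameter $r$. The number $r^{d-1}\Theta(x,r)$ is at least the integral of $e$ over the cube containing $x$. Therefore
\[
\int_{\R^d}\exp\Big(-\frac{|y-x|}{2r}\Big)\frac{e(x)\,dx}{r^{d-1}\Theta(x,r)}\leq C\qquad\text{for all }y.
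\]
Let $\Omega(x)=\int_\eps^1(\partial_r\log\Theta(x,r))_-\,dr$, which is defined for $e\,dx$-a.e. $x$. The last two inequalities and \eqref{equi} yield
\[
\int_\T\Omega\,e\leq C\int_\eps^1\!\!\int_\T k_r\,\frac{dr}r\leq C\int_\eps^1\Big(\Big(\frac\eps r\Big)^{1/(15d)}+\frac1{|\log\eps|}+r\Big)\frac{dr}r\leq C .
\]

Fix $K\geq1$ and $r\in(0,1)$, and let $2K\eps\le r$. If $x\in Z_K$, then $\Theta(x,2K\eps)\geq cK^{1-d}$ by \eqref{seed}. If in addition $\Omega(x)\leq K$, then $\Theta(x,r)\geq c_K:=cK^{1-d}\exp(-K)$. By \eqref{conc} and Markov's inequality, the set $\{\Theta(\cdot,r)<c_K\}$ carries energy at most $C(\eps+1/K)$.

As $n\to\infty$, $\Theta(\cdot,r)$ converges uniformly to the analogous function $\Theta_\mu(\cdot,r)$. Hence
\[
\mu(\{\Theta_\mu(\cdot,r)<c_K/2\})\leq C/K\qquad\text{for all }r\in(0,1).
\]
By Fatou's lemma, the set where $\Theta_\mu(x,r)\to0$ as $r\to0$ has measure at most $C/K$ for every $K$, so it is $\mu$-null. Theorem \ref{allard} shows that $\mathcal V$ is rectifiable. Thus $\mu=\theta\,\cH\llcorner\Sigma$ with $\theta>0$, and $T_n\wto(I-\nu\otimes\nu)\mu$. By \eqref{ac} we may assume that $\Sigma$ contains the interfaces of $\chi$.

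\medskip
\textbf{Step V. The values of the density.}
We may assume that $|b_n|\wto\gamma$. At $\cH$-a.e. $x_0\in\Sigma$ the following hold:
\begin{itemize}
\item $\mu$ has an approximate tangent plane with multiplicity $\theta=\theta(x_0)$, and $x_0$ is a Lebesgue point of $\nu\otimes\nu$ with respect to $\mu$;
\item $\sup_{r\leq1}r^{1-d}(\mu+\gamma)(B_r(x_0))<\infty$;
\item the blow-ups of $\chi$ converge to colours $i$ and $j$, possibly equal, on the two sides of the plane.
\end{itemize}
Fix such a point, put $\nu=\nu(x_0)$, and write $x=x'+t\nu$ with $x'\in\nu^\perp$.

Replacing $p$ by $p(x_0+r\,\cdot)$ and $\eps$ by $\eps/r$ multiplies $e,T,Y$ by $r$ and $b$ by $r^2$. We let $r=r_n\to0$ slowly enough and keep the notation. Then $\eps_n\to0$, and
\begin{itemize}
\item[(a)] $e_n\wto\theta\,\cH\llcorner\nu^\perp$, $T_n\nu\cdot\nu\wto0$, and $p_n$ tends in $L^1_{loc}$ to $i$ on $\{t<0\}$ and to $j$ on $\{t>0\}$;
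\item[(b)] $\int\omega e_n$ is bounded and $\int\omega\,T_n\nu\cdot\nu\to0$;
\item[(c)] $b_n$ is bounded in $L^1_{loc}$ and $Y_n\to0$ in $L^1_{loc}$.
\end{itemize}
Apply Lemma \ref{rigid} at the origin with $\ell=1$. It gives $\int\omega e_n^z\leq C\exp(2|z|)$, and it shows that the functions $y\mapsto\int\omega e_n^y$ tend to zero locally in measure on $\nu^\perp$.

For $z=s\nu+y$ with $y\in\nu^\perp$ and $0\le\tau\le1$, \eqref{tri} gives
\[
|e^z(x-\tau\eps z)-e^{s\nu}(x-\tau\eps s\nu)|\leq e^{-\tau y}(x-\tau\eps s\nu)+e^{(1-\tau)y}(x+(1-\tau)\eps s\nu).
\]
By dominated convergence, we may therefore replace $e^z(x-\tau\eps z)$ by $e^{s\nu}(x-\tau\eps s\nu)$ in the definitions of $e_n$ (where $\tau=0$) and of $T_n$, with errors that vanish in $L^1_{loc}$.

Let $\psi\in C^1_c((-4,4);[0,1])$ equal $1$ on $[-3,3]$, and put
\[
\Phi_n(x',s)=\int\psi(t)e_n^{s\nu}(x'+t\nu)\,dt,\qquad f_n=\int g\,\Phi_n\,ds,\qquad h_n=\int(2-s^2)g\,\Phi_n\,ds .
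\]
A shift by $\tau\eps s$ changes $\psi$ by at most $C\eps|s|$. Hence, in $L^1_{loc}(\nu^\perp)$,
\begin{equation}\label{proj}
\int\psi e_n\,dt=f_n+o(1),\qquad\int\psi T_n\,dt=f_n(I-\nu\otimes\nu)+h_n\,\nu\otimes\nu+o(1).
\end{equation}
By (a), $f_n\wto\theta$ and $h_n\wto0$.

We claim that $f_n\to\theta$ locally in measure. The argument is that of Allard's strong constancy lemma \cite{Allard2}. Let $\phi\in C_c^\infty(\nu^\perp)$, and test \eqref{div} with $\psi(t)\phi(x')\xi(x')$, where $\xi$ is tangential. By \eqref{proj} and (c),
\[
\nabla(\phi f_n)=b_n'+\dv Y_n'\quad\text{in }\nu^\perp,
\]
where $b'_n,Y'_n$ are bounded functions supported in a fixed ball, $\|b_n'\|_1\leq C$ and $\|Y_n'\|_1\to0$. Thus
\[
\phi f_n=(1-\Delta)^{-1}(\phi f_n-\dv b_n')-(1-\Delta)^{-1}\dv\dv Y_n'.
\]
The last term tends to zero in distributions, and also in measure by the weak $L^1$ estimate of Calder\'on and Zygmund. The first term on the right is relatively compact in $L^1_{loc}$, since it consists of convolutions of $L^1$-bounded sequences with fixed integrable kernels. Its limit must be $\phi\theta$, and the claim follows.

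Next we apply Lemma \ref{line} on each normal line. Fix a ball $B'\subset\nu^\perp$. For $t_n\in(1,2)$, let $\tilde p_n$ equal $p_n$ for $|t|<t_n$, the colour $i$ for $t\leq-t_n$, and the colour $j$ for $t\geq t_n$. Define $\widetilde\Phi_n$ like $\Phi_n$, with $\tilde p_n$ in place of $p_n$ and without the factor $\psi$. If $\eps|s|>1/2$, both functions are at most $C|s|$. If $\eps|s|\leq1/2$, then
\[
|\widetilde\Phi_n-\Phi_n|\leq\int_{\frac12\leq|t|\leq4}e_n^{s\nu}\,dt+\kappa\int_0^{|s|}\Big[\sigma\big(p_n(x'+(t_n-\eps a)\nu),j\big)+\sigma\big(p_n(x'-(t_n-\eps a)\nu),i\big)\Big]da .
\]
Integrate over $B'$ and over $\{\eps|s|\le1/2\}$ against $(1+s^2)g(s)\,ds$. The first term tends to zero by the Cauchy--Schwarz inequality, because the limit of $e_n$ is supported in $\nu^\perp$. The average of the second term over $t_n\in(1,2)$ tends to zero by (a), so the term itself does for a suitable choice of $t_n$.

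Lemma \ref{line}, applied to $t\mapsto\tilde p_n(x'+\eps t\nu)$, now gives $\dist(f_n,\cC_{ij})\leq Ch_n+o(1)$, with an error that vanishes in $L^1(B')$. We integrate against a nonnegative $\phi\in C_c(B')$ and use $h_n\wto0$, the claim and Fatou's lemma. This gives $\theta\in\cC_{ij}$.
\end{proof}

It remains to prove the three lemmas. The first and the third use the following identities. For a locally bounded function $\Phi$ on $[0,\infty)$ with at most exponential growth, put
\[
m(s)=\frac1{s^2}\int_0^s\Phi,\qquad\Gamma(s)=\int_0^s\big[\Phi(a)+\Phi(s-a)-\Phi(s)\big]da=2\int_0^s\Phi-s\Phi(s).
\]
Since $g'=-sg$, we have
\begin{equation}\label{oned}
m'=-\frac{\Gamma}{s^3},\qquad\int_0^\infty(2-s^2)g\,\Phi=\int_0^\infty sg\,\Gamma,\qquad\int_0^\infty g\,\Phi=\int_0^\infty s^3g\,m .
\end{equation}

\begin{proof}[Proof of Lemma \ref{rigid}]
Fix $x$ and let $F(z)=\overline{e^z}(x)$. By \eqref{tri}, $e^{z+z'}\leq e^z+e^{z'}(\cdot+\eps z)$. A translation by $\eps z$ changes $\omega_\ell$ by a factor of at most $\exp(|z|/N)$. Hence
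\[
F(z+z')\leq F(z)+\exp(|z|/N)F(z').
\]
For $|z|\leq1$, we average $F(z)\leq F(z')+3F(z-z')$ over $z'\in B_1$ and find $F(z)\leq C\bar e$. Cutting a general $z$ into $\lceil|z|\rceil$ equal pieces gives \eqref{growth}.

If $\bar e(x)=0$, there is nothing more to prove. Otherwise we divide all quantities by $\bar e(x)$, so that $\bar e=1$. Then
\begin{gather}
F(z+z')\leq F(z)+F(z')+CN^{-1}\exp(2|z|+2|z'|),\label{sub}\\
\bar T=\int G(z)(2I-z\otimes z)F(z)\,dz+O(N^{-1}).\label{TF}
\end{gather}
Put $\varphi(s)=\int_{\nu^\perp}G_\perp(y)F(s\nu+y)\,dy$. Let $y_1,y_2,y_3$ be independent centred Gaussian vectors in $\nu^\perp$ with covariance $\frac12I$. Each of $y_1-y_2$, $y_2-y_3$ and $y_1-y_3$ has density $G_\perp$. Taking expectations in \eqref{sub} with $z=a\nu+y_1-y_2$ and $z'=a'\nu+y_2-y_3$, we get
\begin{equation}\label{sub1}
\varphi(a+a')\leq\varphi(a)+\varphi(a')+CN^{-1}\exp(2|a|+2|a'|).
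\end{equation}

We use \eqref{oned} with $\Phi(s)=\varphi(s)+\varphi(-s)$. By \eqref{sub1}, $\Gamma(s)\geq-CN^{-1}s\exp(2s)$. By \eqref{TF}, $\bar T\nu\cdot\nu=\int_0^\infty sg\Gamma+O(N^{-1})$. For $C_0$ large enough it follows that
\[
\int_0^\infty sg|\Gamma|+\frac1N\leq\lambda_\nu\leq C,\qquad|\bar T\nu\cdot\nu|\leq C\lambda_\nu .
\]
For $0<s\leq1$, the first identity in \eqref{oned} gives $m(s)\leq C+Cs^{-4}\lambda_\nu$. Also $\varphi(0)\leq\Phi+C/N$ on $(0,1)$, by \eqref{sub1}. Hence
\[
\varphi(0)\leq s\,m(s)+C/N\leq Cs+Cs^{-3}\lambda_\nu .
\]
The choice $s=\min(1,\lambda_\nu^{1/4})$ yields $\varphi(0)\leq C\lambda_\nu^{1/4}$. By H\"older's inequality and \eqref{growth},
\[
\int_{\nu^\perp}G_\perp(y)(1+|y|^2)F(y)\,dy\leq C\varphi(0)^{4/5}\leq C\lambda_\nu^{1/5}.
\]

Finally, by \eqref{TF},
\[
\bar T-(I-\nu\otimes\nu)=\int G(z)(I+\nu\otimes\nu-z\otimes z)F(z)\,dz+O(N^{-1}).
\]
Its $(\nu,\nu)$ entry is $\bar T\nu\cdot\nu$, which we have bounded. The other entries of the integral vanish if $F(s\nu+y)$ is replaced by $F(s\nu)$. By \eqref{sub},
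\[
|F(s\nu+y)-F(s\nu)|\leq F(y)+F(-y)+CN^{-1}\exp(2|s|+4|y|),
\]
so this replacement costs at most $C\lambda_\nu^{1/5}$.
\end{proof}

The next proof modifies the transport argument of Serre \cite{Serre} so as to produce a field with bounded gradient. The bound is what allowed errors in $L^1$ in Step III. A related planar inequality with such errors appears in \cite{DPP}.

\begin{proof}[Proof of Lemma \ref{field}]
Choose a continuous $f:\R^d\to(0,1]$ with $f=1$ on $A$ and $\int f\leq2|A|$. Define $r$ by $|B_r|=\int f$, and let $B$ be an open ball containing $A+\overline{B_r}$. Let $\mathcal K$ be the set of convex $r$-Lipschitz functions on $\overline B$ that vanish at the centre. It is convex, and compact for uniform convergence.

Let $\psi\in\mathcal K$. The map $x\mapsto x+\nabla\psi(x)$ does not decrease distances, so
\[
c_\psi:=\int_Bf(x+\nabla\psi(x))\,dx\leq\int f=|B_r| .
\]
By Theorem \ref{brenier}, there is a unique $\widehat\psi\in\mathcal K$ whose gradient pushes the positive density $c_\psi^{-1}f(x+\nabla\psi)$ on $B$ to the uniform law on $B_r$. Uniform convergence of convex functions implies a.e. convergence of their gradients. With uniqueness and compactness, this shows that $\psi\mapsto\widehat\psi$ is continuous. Schauder's theorem gives a fixed point $\psi$, and then
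\begin{equation}\label{MA}
\det\nabla^2\psi(x)\geq f(x+\nabla\psi(x))\quad\text{for a.e. }x\in B.
\end{equation}

Extend $\psi$ to a convex $r$-Lipschitz function on $\R^d$. Put $X=(\mathrm{id}+\partial\psi)^{-1}$ and $\xi=\mathrm{id}-X$. The field $\xi$ is the gradient of the Moreau envelope of $\psi$. Hence $|\xi|\leq r$ and $0\leq\nabla\xi\leq I$; in particular $X(A)\subset B$.

Where $\det\nabla X=0$, the matrix $\nabla\xi$ has the eigenvalue $1$. By the area formula, for a.e. $y\in A$ with $\det\nabla X(y)>0$, the point $x=X(y)$ is one at which $\partial\psi$ is differentiable and \eqref{MA} holds. There $x+\nabla\psi(x)=y$, so $\nabla^2\psi(x)$ has an eigenvalue at least $1$. Then $\nabla\xi(y)=I-(I+\nabla^2\psi(x))^{-1}$ has an eigenvalue at least $1/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{line}]
The function $\Phi$ is even and subadditive, so $\Gamma\geq0$. Fix $s>0$, and let $t,t'$ be independent and uniform in $(0,s)$. At each point $y$ of the grids $t+s\Z$ and $t'+s\Z$, draw independently a colour with law $u(y)$. Let $X$, $X'$ and $X''$ be the lengths of the chains of colours read along the first grid, the second grid and their union.

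The variables $X$ and $X'$ are independent, take values in $\cC_{ij}$, and have mean $\Phi(s)/s$. By (H1), $X''\geq\max(X,X')$. Moreover $\mathbb EX''=2m(s)=\mathbb EX+\Gamma(s)/s^2$. Thus
\[
\mathbb E|X-\mathbb EX|\leq\mathbb E|X-X'|\leq2\Gamma(s)/s^2,
\]
and consequently $\dist(2m(s),\cC_{ij})\leq3\Gamma(s)/s^2$.

The measure $\varpi=\kappa s^3g\,ds$ is a probability on $(0,\infty)$, and $\kappa\int_\R g\Phi=\int2m\,d\varpi$ by \eqref{oned}. Since $\varpi((0,s))\,\varpi((s,\infty))\leq Cs^4g(s)$,
\[
\iint|m(s)-m(s')|\,d\varpi(s)\,d\varpi(s')\leq C\int_0^\infty s^4g|m'|=C\int_0^\infty sg\,\Gamma .
\]
Averaging the bound on $\dist(2m(s),\cC_{ij})$ with respect to $\varpi$ gives $\dist(\kappa\int_\R g\Phi,\cC_{ij})\leq C\int_0^\infty sg\Gamma$. We conclude by \eqref{oned}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

We apply Theorem \ref{tool} to the field $p$ of transition probabilities \eqref{potts}. We begin with estimates that hold for every configuration.

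\subsection{Preliminaries}
Throughout, $L$ is large, and functions on $\Lambda_L$ are extended as constants to the cells. Let $Q$ be the convolution with $G_{\eps/\sqrt2}$, so that $P=Q^2$. Given a configuration $\chi$, let $e$ and $T$ be the energy density and the stress tensor of $p$, and put
\[
\zeta=p-\chi,\qquad E=\int e,\qquad D=\frac1{\eps^3}\int|Q\zeta|_\sigma^2,\qquad\rho=\frac L{R^2},\qquad\eta=|\log\eps|^{-5}.
\]
Note that $\rho\to0$ and $R^{-2}=\rho^2\eps^2$. By (H2), $\|P\zeta\|_2\leq\|Q\zeta\|_2\leq C\eps^{3/2}D^{1/2}$.

We write $\cO$ for any quantity bounded in absolute value by $o(1)(1+E+D)$. Here $o(1)\to0$ as $L\to\infty$, uniformly over configurations and over test functions that are bounded in $C^3$.

Let $S(u)=\sum u_i\log u_i$ and
\[
\Psi(U)=\min_{u\in\cP}\big\{u\cdot U+\beta^{-1}S(u)\big\}.
\]
The function $\Psi$ is Lipschitz, uniformly in $\beta$, and $p_x$ is a minimizer for $U=U_x$. The continuum counterpart of $U$ is the smooth field $V=\sigma P\chi$.

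We write $(Ju)_x=\sum_yJ(x-y)u_y$. The midpoint rule on each cell, or pair of cells, gives
\begin{equation}\label{quad}
\begin{gathered}
|U_x-V(x)|\leq CR^{-2},\\
\Big|L^{-d}\sum_x\phi(x)\sigma(u_x,(Ju')_x)-\int\phi\,\sigma(u,Pu')\Big|\leq\frac{C\|\phi\|_{C^2}}{R^2}\min\big\{\|u\|_1\|u'\|_\infty,\|u\|_\infty\|u'\|_1\big\}.
\end{gathered}
\end{equation}
The omitted diagonal weight is $O(R^{-d})$, and it is included in these errors because $d\geq2$.

If $u\in\cP$ and $u_i\geq2/3$, then $(\sigma u)_j-(\sigma u)_i\geq\sigma_{ij}/3$ for all $j$, by (H1). With \eqref{quad} and (H3) this gives the following property.
\begin{itemize}
\item[$(*)$] If $(P\chi)_i\geq3/4$ at some point of the cell of $x$, then the minimizers in $\Psi(U_x)$ and in $\Psi(V(x))$ give the colour $i$ a probability at least $1-\eps^2$.
\end{itemize}

Finally, let $\mathsf m(x)=\int G(z/2)|\chi(x+\eps z)-\chi(x)|\,dz$. For $|y-x|\leq\eps$,
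\begin{equation}\label{maj}
|P\chi(y)-\chi(x)|+\eps|\nabla V(y)|+\eps^2|\nabla^2V(y)|\leq C\,\mathsf m(x).
\end{equation}

\begin{lemma}\label{basic}
Put $\widehat E=1+E+\sqrt{\eps D}$. Then
\begin{equation}\label{basic1}
\|\zeta\|_1+\int\mathsf m+\int p\cdot V\leq C\eps\widehat E,\qquad\frac1{\eps\beta}\int|S(p)|\leq C\eta(1+E).
\end{equation}
Moreover $p$ satisfies \eqref{hyp3} with $M=C(1+D)$.
\end{lemma}

\begin{proof}
We have $\int p\cdot V=\int\sigma(p,Pp)-\int\sigma(p,P\zeta)\leq C\eps\widehat E$. By \eqref{tri}, \eqref{split} and the symmetry of $P$,
\[
\|\zeta\|_1\leq C\int\sigma(p,\chi)=C\int\sigma(p-Pp,\chi)+C\int p\cdot V\leq C\eps\widehat E .
\]
The bound on $\mathsf m$ follows from $\chi=p-\zeta$ and \eqref{growth}.

With $v=1-\max_ip_i\leq C\eps e$, we have $|S(p)|\leq Cv(1+|\log v|)\leq C(v|\log\eps|+\eps)$. Since $\beta\geq|\log\eps|^6$, this gives the second inequality.

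If $(Pp)_i>7/8$ and $|P\zeta|\leq1/8$ at a point, then $1-p_i\leq\eps^2$ there, by $(*)$. The set $\{|P\zeta|>1/8\}$ has measure at most $C\eps^3D$. This proves \eqref{hyp3}.
\end{proof}

The next lemma says that $p$ is almost optimal for the continuum field. The error is quadratic in the lattice spacing even for $\beta=\infty$, and this gives the range $L\ll R^2$.

\begin{lemma}\label{almost}
We have $\displaystyle\int\big[p\cdot V+\beta^{-1}S(p)-\Psi(V)\big]\leq CR^{-2}\eps\widehat E$.
\end{lemma}

\begin{proof}
By \eqref{maj} and the midpoint rule, $\int p\cdot V$ differs from $L^{-d}\sum p_x\cdot V(x)$ by at most $CR^{-2}\int\mathsf m$.

Let $p'_x$ be a minimizer in $\Psi(V(x))$. Since $p_x$ is a minimizer in $\Psi(U_x)$,
\[
p_x\cdot V(x)+\beta^{-1}S(p_x)-\Psi(V(x))\leq(p_x-p_x')\cdot(V(x)-U_x)\leq CR^{-2}|p_x-p'_x| .
\]
By $(*)$ and \eqref{maj}, $|p_x-p_x'|\leq C(\mathsf m+\eps^2)$ throughout the cell of $x$.

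It remains to compare $W(0)$ with $\int\Psi(V)$, where $W(y)=L^{-d}\sum_x\Psi(V(x+y))$. The function $W$ is $L^{-1}\Z^d$-periodic and has mean $\int\Psi(V)$. Let $y_0$ be a minimum point of $W$ in the closed cell of the origin, and let $p_x''$ be a minimizer in $\Psi(V(x+y_0))$. The smooth function
\[
\widetilde W(y)=W(y_0)+L^{-d}\sum_xp_x''\cdot\big(V(x+y)-V(x+y_0)\big)
\]
satisfies $\widetilde W\geq W\geq W(y_0)=\widetilde W(y_0)$, so $\nabla\widetilde W(y_0)=0$. By \eqref{maj},
\[
W(0)-\int\Psi(V)\leq\widetilde W(0)-\widetilde W(y_0)\leq CR^{-2}\int\mathsf m .
\]
We add the three estimates and use \eqref{basic1}.
\end{proof}

\begin{lemma}\label{first}
The field $p$ satisfies \eqref{hyp2} with $M=C(1+E+D)$. For smooth $\xi$ and smooth $\phi\geq0$,
\begin{gather}
\int T:\nabla\xi=\frac{2\kappa}\eps\int\sigma(p,\xi\cdot\nabla P\zeta)+\cO,\label{EL}\\
2\Big|\int T:\nabla(\phi\xi)\Big|\leq\frac{4\kappa}{\eps^3}\int\phi|Q\zeta|_\sigma^2+\int\phi\,(eI-T)\xi\cdot\xi+\cO .\label{young}
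\end{gather}
\end{lemma}

\begin{proof}
We have $\int T:\nabla\xi=\iint G(z)e^z(x)\big[2\dv\xi(x)-\eps^{-1}z\cdot(\xi(x+\eps z)-\xi(x))\big]dz\,dx$. The symmetry $(x,z)\mapsto(x+\eps z,-z)$ turns this into
\begin{equation}\label{var}
\int T:\nabla\xi=\frac{2\kappa}\eps\int\sigma\big(p,\,Pp\,\dv\xi+\xi\cdot\nabla Pp\big).
\end{equation}

Suppose that $\|\xi\|_\infty+\eps\|\nabla\xi\|_\infty\leq1$. The maps $X=\mathrm{id}\pm\xi/L$ are diffeomorphisms of $\T$, so
\[
\int\Psi(V)=\int\Psi(V\circ X)\det\nabla X\leq\int\big[p\cdot V\circ X+\beta^{-1}S(p)\big]\det\nabla X .
\]
Here $\det\nabla X=1\pm L^{-1}\dv\xi+O(R^{-2})$ and $V\circ X=V\pm L^{-1}\xi\cdot\nabla V+O(R^{-2}\mathsf m)$. The two first order terms are $O(R^{-1})$ and $O(R^{-1}\mathsf m)$ respectively. Using both signs and Lemmas \ref{basic} and \ref{almost}, we find
\[
\frac1\eps\Big|\int\big(p\cdot V+\beta^{-1}S(p)\big)\dv\xi+p\cdot(\xi\cdot\nabla V)\Big|\leq CLR^{-2}\widehat E=C\rho\widehat E .
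\]

We insert $Pp=P\chi+P\zeta$ in \eqref{var}, and use \eqref{basic1} and $\eps^{-1}\|P\zeta\|_1\leq C\sqrt{\eps D}$. By homogeneity, \eqref{EL} follows for every $\xi\in C^1$, with an error at most
\[
C(1+E+D)\big(\rho\|\xi\|_\infty+\eta\|\nabla\xi\|_\infty\big).
\]
For a Lipschitz function $f$ we have $|\nabla Q(fp)-f\nabla Qp|\leq C\|\nabla f\|_\infty$. Hence, with an error of the same size,
\begin{equation}\label{EL2}
\int T:\nabla\xi=-\frac{2\kappa}\eps\int\sigma(\xi\cdot\nabla Qp,Q\zeta)+\cO .
\end{equation}
As in \eqref{split}, $\eps\|\nabla Qp\|_2^2\leq C\|\nabla Qp\|_1\leq CE$. The main term in \eqref{EL2} is thus at most $C\sqrt{ED}\,\|\xi\|_\infty$, and \eqref{hyp2} follows.

Let $B=\phi\,\xi\otimes\xi$. The definition of $T$ and the same commutator bound give
\[
\int B:(eI-T)=\kappa\eps\int\sigma(p,B:\nabla^2Pp)+O(\eps E)=\kappa\eps\int\phi\,|\xi\cdot\nabla Qp|^2_\sigma+O(\eps E).
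\]
Inequality \eqref{young} follows from \eqref{EL2}, applied to $\phi\xi$, and Young's inequality.
\end{proof}

Let $\cL$ be the generator of the dynamics. The functional that we follow in time is
\[
\cF_\phi=\frac\kappa{\eps L^d}\sum_x\phi(x)\big[2\Psi(U_x)-\chi_x\cdot U_x\big].
\]
It is the localized energy, corrected by twice the gap $\chi_x\cdot U_x-\Psi(U_x)\geq0$. This gap is a classical Lyapunov function for best response dynamics in game theory \cite{HS}. Here the correction produces the sharp constant in (B3). Note that
\begin{equation}\label{below}
\cF_\phi\leq\int\phi\,d\mu^L\qquad\text{for }\phi\geq0.
\end{equation}

\begin{lemma}\label{lyap}
We have $\cF_1\geq\frac12E+\eps^2D-1$. For smooth $\phi$,
\begin{equation}\label{same}
\cF_\phi=\int\phi e+\cO,\qquad\int\phi\,d\mu^L=\int\phi e+\cO .
\end{equation}
If moreover $\phi\geq0$, then
\begin{equation}\label{drift}
\cL\cF_\phi\leq-\frac{4\kappa}{\eps^3}\int\phi|Q\zeta|_\sigma^2-\int T:\nabla^2\phi+\cO .
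\end{equation}
\end{lemma}

\begin{proof}
For a polynomial $f$, the function $\int f(z)G(z)\zeta(\cdot+\eps z)\,dz$ is a polynomial in $\eps\nabla$ applied to $Q(Q\zeta)$. Its $L^2$ norm is therefore at most $C\|Q\zeta\|_2$. Expanding $\phi$ to second order, we get
\begin{equation}\label{com1}
\big\|P(\phi\zeta)-\phi P\zeta-\eps^2\nabla\phi\cdot\nabla P\zeta\big\|_1\leq C\big(\eps^2\|Q\zeta\|_2+\eps^3\|\zeta\|_1\big)=\eps^3\cO .
\end{equation}
Next,
\[
\int\phi\,\big[\sigma(\zeta,P\zeta)-\sigma(Q\zeta,Q\zeta)\big]=\iint G(z)\,a(x,z)\,\sigma\big(\zeta(x),\zeta(x+\eps z)\big)\,dz\,dx,
\]
where
\[
a=\frac{\phi(x)+\phi(x+\eps z)}2-(G_{\eps/2}*\phi)\Big(x+\frac{\eps z}2\Big)=\frac{\eps^2}8\nabla^2\phi(x):(z\otimes z-I)+O\big(\eps^3(1+|z|^3)\big).
\]
The same reasoning then gives
\begin{equation}\label{com2}
\int\phi\,\sigma(\zeta,P\zeta)=-\int\phi|Q\zeta|_\sigma^2+\eps^3\cO .
\end{equation}

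Since $2p-\chi=p+\zeta$, estimates \eqref{quad} and \eqref{basic1} yield
\begin{align*}
\cF_\phi&=\frac\kappa\eps\int\phi\,\sigma\big(p+\zeta,P(p-\zeta)\big)+O(\eta(1+E)),\\
\int\phi\,d\mu^L&=\frac\kappa\eps\int\phi\,\sigma\big(p-\zeta,P(p-\zeta)\big)+O(\eps).
\end{align*}
For $\phi=1$ the first main term equals $E+\kappa\eps^2D$, which proves the lower bound. In general, the terms containing $\zeta$ are bounded by $C\eps^{-1}(\|P\zeta\|_1+\|P(\phi\zeta)\|_1)$. This is $\cO$ by \eqref{com1}, and \eqref{same} follows.

We have $\cL\chi_x=2\eps^{-2}\zeta_x$ and $\cL U_x=2\eps^{-2}\sigma(J\zeta)_x$. The inequality $\Psi(U')-\Psi(U_x)\leq p_x\cdot(U'-U_x)$ gives $\cL\Psi(U_x)\leq p_x\cdot\cL U_x$. Since $J(0)=0$, no update changes both $\chi_x$ and $U_x$, so the product rule is exact for $\chi_x\cdot U_x$. Therefore
\[
\cL\cF_\phi\leq\frac{2\kappa}{\eps^3L^d}\sum_x\phi(x)\big[2\sigma(\zeta,J\zeta)+\sigma(p,J\zeta)-\sigma(\zeta,Jp)\big]_x .
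\]
By \eqref{quad}, replacing the sum by an integral and $J$ by $P$ costs at most $C\eps^{-3}R^{-2}\|\zeta\|_1\leq C\rho^2\widehat E=\cO$. Then \eqref{com1} and \eqref{com2} give
\[
\cL\cF_\phi\leq-\frac{4\kappa}{\eps^3}\int\phi|Q\zeta|_\sigma^2-\frac{2\kappa}\eps\int\sigma(p,\nabla\phi\cdot\nabla P\zeta)+\cO .
\]
We conclude by \eqref{EL} with $\xi=\nabla\phi$.
\end{proof}

To control the phases in time we use $\vartheta(s)=3s^2-2s^3$ and $\mathcal N_{\phi,i}=\int\phi\,\vartheta(P\chi_i)$.

\begin{lemma}\label{time}
We have
\[
|\cL\mathcal N_{\phi,i}|\leq C\Big(D\int\phi^2e\Big)^{1/2}+C\|\phi\|_\infty(\eps D+\rho^2).
\]
If $X$ is $\cF_\phi$ or $\mathcal N_{\phi,i}$, the martingale $M_X(t)=X(t)-X(0)-\int_0^t\cL X$ satisfies
\[
\mathbb E\sup_{t\leq t_*}|M_X(t)|^2\leq Ct_*\|\phi\|_\infty^2\,\rho^2 .
\]
\end{lemma}

\begin{proof}
One update changes $P\chi$ by a function whose squared $L^2$ norm is at most $CL^{-d}R^{-d}$. By Taylor's formula,
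\[
\cL\mathcal N_{\phi,i}=\frac2{\eps^2}\int\phi\,\vartheta'(P\chi_i)\,P\zeta_i+O\big(\|\phi\|_\infty\eps^{-2}R^{-d}\big),
\]
and $\eps^{-2}R^{-d}\leq\rho^2$. Since $\vartheta'(s)=6s(1-s)$, \eqref{tri} gives $0\le\vartheta'(P\chi_i)\leq C(\sqrt{\eps e}+|P\zeta|)$. The first claim follows from the Cauchy--Schwarz inequality.

The jumps of $X$ are at most $C\|\phi\|_\infty\eps^{-1}L^{-d}$, and the total rate of updates is $2\eps^{-2}L^d$. Since $\eps^{-4}L^{-d}\leq\rho^2$, the second claim follows from Doob's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal T$ be the countable set of trigonometric polynomials with rational coefficients. Suppose that the theorem fails, the infimum over an empty set being $+\infty$. Then, for some $\alpha>0$ and along a subsequence, the infimum in \eqref{limit} exceeds $\alpha$ with probability at least $\alpha$.

By Lemma \ref{time} and a diagonal argument, we can choose for each $L$ one trajectory in this event so that all the martingales $M_X$ with $\phi\in\mathcal T$ tend to zero, uniformly on bounded time intervals. We show that a subsequence of these trajectories converges to an element of $\mathcal B$, which is a contradiction. From here on the argument is deterministic. We work on an arbitrary bounded time interval, on which the constants may depend, and we extract diagonal subsequences without further mention.

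\medskip
\textbf{Step I. Estimates on the trajectories.}
By \eqref{drift} with $\phi=1$, \eqref{below} and (H4),
\[
\cF_1(t)+\int_0^tD\leq C+o(1)\int_0^tE .
\]
The lower bound on $\cF_1$ and Gronwall's lemma give
\begin{equation}\label{apriori}
\sup_t\,(E+\eps^2D)+\int D\,dt\leq C .
\end{equation}
Hence every term $\cO$ tends to zero in $L^1(dt)$. By \eqref{basic1}, $\sup_t\|\zeta\|_1\leq C\sqrt\eps$.

\medskip
\textbf{Step II. Compactness.}
For the configurations we follow the scheme of \cite{IIS}. By \eqref{split} and Step I, uniformly in time,
\[
\|\chi^L-Pp\|_1\leq C\sqrt\eps,\qquad\|\nabla Pp\|_1\leq C .
\]
Consequently, for every $\tau>0$,
\begin{equation}\label{balance}
\|\chi^L(t)-G_\tau*\chi^L(t)\|_1\leq C(\tau+\sqrt\eps).
\end{equation}
In particular $\mathcal N_{\phi,i}-\int\phi\chi_i^L\to0$ uniformly in time. Lemma \ref{time} then gives, for $\phi\in\mathcal T$ and uniformly in $s<t$,
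\begin{equation}\label{holder}
\Big|\int\phi\,\big(\chi_i^L(t)-\chi_i^L(s)\big)\Big|\leq C\int_s^t\Big(D\int\phi^2e\Big)^{1/2}+o(1).
\end{equation}
The right side is at most $C\|\phi\|_\infty\sqrt{t-s}+o(1)$. By the Arzel\`a--Ascoli theorem, $\chi^L(t)$ converges weakly, uniformly in $t$, to a weakly continuous curve $\chi(t)$. By \eqref{balance}, both the uniform convergence and the continuity hold in $L^1$. Each $\chi(t)$ is a partition, $\chi(0)=\chi^0$, and $p(t)\to\chi(t)$ in $L^1$.

We turn to the energies. Let $0\leq\phi\in\mathcal T$. By \eqref{drift}, the function
\[
t\mapsto\cF_\phi(t)-M_{\cF_\phi}(t)-C_\phi\int_0^t(1+D)
\]
is nonincreasing. It is bounded in $L^1(dt)$ by \eqref{same}. Helly's theorem and \eqref{same} provide measures $\mu_t$ such that, for a.e. $t$,
\[
e(t)\wto\mu_t,\qquad\mu^L_t\wto\mu_t,\qquad\cF_\phi(t)\to\int\phi\,d\mu_t\quad(\phi\in\mathcal T).
\]
The masses $\mu_t^L(\T)=E+\cO$ converge in $L^1(dt)$, and so $\int\|\mu^L_t-\mu_t\|_*\,dt\to0$.

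\medskip
\textbf{Step III. Passing to the limit.}
By Fatou's lemma, $\liminf D(t)<\infty$ for a.e. $t$. Along any subsequence on which $D(t)$ is bounded, $p(t)$ satisfies the hypotheses of Theorem \ref{tool}, by \eqref{apriori} and Lemmas \ref{basic} and \ref{first}. This proves (B1).

It also shows that $T(t)\wto(I-\nu\otimes\nu)\mu_t$ along every such subsequence, because this limit is determined by $\mu_t$. We have $\int|T(t)|\leq C$, and the set of times where $D>K$ has measure at most $C/K$. We apply dominated convergence on the set $\{D\leq K\}$ and then let $K\to\infty$. For every continuous matrix field $B(t,x)$ we obtain
\begin{equation}\label{Tlim}
\int\Big|\int B:T\,dx-\int B:(I-\nu\otimes\nu)\,d\mu_t\Big|\,dt\to0 .
\end{equation}

Let $\xi(t,x)$ be smooth. We integrate \eqref{young} with $\phi=1$ in time and use \eqref{Tlim}:
\[
2\Big|\iint(I-\nu\otimes\nu):\nabla\xi\,d\mu_t\,dt\Big|\leq C+\iint(\xi\cdot\nu)^2\,d\mu_t\,dt .
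\]
Replacing $\xi$ by its multiples, we bound the left side by $C\|\xi\cdot\nu\|_{L^2(\mu_tdt)}$. The Riesz theorem gives a field $H$ parallel to $\nu$, square integrable on bounded time intervals, for which the identity in (B2) holds.

Now let $0\leq\phi\in\mathcal T$. By \eqref{drift} and \eqref{young},
\[
\cL\cF_\phi\leq\int T:\nabla(2\phi\xi-\nabla\phi)+\int\phi\,(eI-T)\xi\cdot\xi+\cO .
\]
We integrate in time and pass to the limit. For all $t_1<t_2$ outside a null set,
\[
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\leq\int_{t_1}^{t_2}\!\!\int\big(H\cdot\nabla\phi-2\phi H\cdot\xi+\phi(\xi\cdot\nu)^2\big)\,d\mu_t\,dt .
\]
By \eqref{below} and (H4), this also holds for $t_1=0$ with $\mu_0:=\mu^0$. Letting $\xi\to H$ in $L^2(\mu_tdt)$ gives (B3) for these times and this $\phi$. By density it holds for all nonnegative $\phi\in C^1(\T)$. The choice $\phi=1$ shows that $H$ is square integrable on the whole half-line.

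For such $\phi$, the function $t\mapsto\int\phi\,d\mu_t$ is, outside the null set, the sum of a continuous function and a nonincreasing one. At the exceptional times $t>0$ we define $\mu_t$ as the limit from the left. The inequality then holds for all $t_1<t_2$, and $t\mapsto\mu_t$ is weakly continuous outside a countable set. For a time-dependent $\phi$, we freeze $\phi$ on each interval of a subdivision of $[t_1,t_2]$, add the inequalities, and let the mesh tend to zero. This proves (B3).

\medskip
\textbf{Step IV. The motion of the phases.}
Write $\mu=\mu_t\,dt$. We add \eqref{holder} over a subdivision $(t_k)$, with a different $\phi_k\in\mathcal T$ on each interval. By \eqref{apriori} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_k\int\phi_k\big(\chi_i(t_{k+1})-\chi_i(t_k)\big)\Big|\leq C\Big(\sum_k\int_{t_k}^{t_{k+1}}\!\!\int\phi_k^2\,d\mu_t\,dt\Big)^{1/2}.
\]
By approximation, $|\iint\chi_i\,\partial_t\phi|\leq C\|\phi\|_{L^2(\mu)}$ for all test functions $\phi$. Together with (B1), this shows that $\chi_i\in BV_{loc}((0,\infty)\times\T)$ and $|\nabla_{t,x}\chi_i|\ll\mu$.

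As in \cite{MR,ST}, it remains to see that $(1,H)$ is tangent to the space-time interfaces. By (B3), the distribution $\partial_t\mu+\dv(H\mu)$ is nonpositive, so it is a Radon measure. Let $u$ be a $C^1$ function on an open subset of space-time, and let $\phi$ be a test function on that set. Choose $f\in C_c^1(\R)$ with $f'(0)=1$. We test the distribution with $\tau\phi f(u/\tau)$, which tends to zero uniformly as $\tau\to0$. Dominated convergence gives
\[
\int_{\{u=0\}}\phi\,(\partial_tu+H\cdot\nabla u)\,d\mu=0 .
\]
Thus $(1,H)$ is tangent to any given $C^1$ hypersurface at $\mu$-a.e. point of it. The measure $\nabla_{t,x}\chi_i$ is concentrated on countably many such hypersurfaces and is normal to them. Hence $(1,H)\cdot\nabla_{t,x}\chi_i=0$, which is (B4).

We have shown that $(\chi,\mu)\in\mathcal B$. The convergences of Step II contradict the choice of the trajectories, and the theorem follows. \qed

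\subsection{Proof of Corollary \ref{cor}}
Let $(\chi,\mu)\in\mathcal B$. Huisken's monotonicity formula \cite[Ch.~3]{Tonegawa} follows from (B2) and (B3), applied to the periodized backward heat kernel. It states that $\cG_s*\mu_t\leq\cG_{s+t-t_1}*\mu_{t_1}$ for $s>0$ and $t>t_1\geq0$. Letting $s\to0$, we get
\begin{equation}\label{huisken}
\theta(t,x)\leq\cG_{t-t_1}*\mu_{t_1}(x)\qquad\text{for a.e. $t>t_1$ and $\mu_t$-a.e. $x$.}
\end{equation}
A chain of positive length less than $2\min_{i\ne j}\sigma_{ij}$ changes colour exactly once. Taking $t_1=0$ and using (B1), we obtain part 1.

For part 2 we use the uniqueness theorem of Fischer, Hensel, Laux and Simon \cite[Th.~1]{FHLS}: in the plane, a $BV$ solution with the same initial datum as a strong solution coincides with it as long as the latter exists. A $BV$ solution is an evolving partition with square integrable normal velocities that satisfies the weak form of the curvature equation and the energy dissipation inequality. These properties follow from (B2)--(B4) when $\mu_t=\mu_{\chi(t)}$ for a.e. $t$ and the initial measure is at most the surface energy of the initial partition.

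Let $t_1\in[0,t_*]$ be the largest time such that $\chi=\bar\chi$ on $[0,t_1]$ and $\mu_t=\mu_{\bar\chi(t)}$ for a.e. $t\leq t_1$. Suppose that $t_1<t_*$. By (B3), or by the assumption on $\mu^0$ if $t_1=0$, we have $\mu_{t_1}\leq\mu_{\bar\chi(t_1)}$.

The blow-ups of the network are lines and unions of three half-lines at $120^\circ$, whose Gaussian density ratios are at most $3/2$. So, for small $s$, the function $\cG_s*\mu_{t_1}$ is less than $2$ everywhere, and less than $1$ in a fixed neighbourhood of the boundary of the square. By \eqref{huisken}, for a.e. $t$ in some interval $(t_1,t_2)$ we have $\mu_t=\mu_{\chi(t)}$, and this measure vanishes in that neighbourhood. By continuity in time, $\chi$ keeps the outer colour there.

Extending $\chi$ to $\R^2$ by the outer colour gives a $BV$ solution on $[t_1,t_2)$ that starts from $\bar\chi(t_1)$. It coincides with $\bar\chi$, contrary to the choice of $t_1$. Hence $t_1=t_*$ for every element of $\mathcal B$, and Theorem \ref{main} gives the result. \qed

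\end{document}
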